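\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Dnc}{\mathcal{D}_{\operatorname{nc}}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\eu}[1]{\lVert#1\rVert_2}
\newcommand{\skp}[2]{\langle #1,#2\rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Embeddings into arbitrary normed spaces]{Johnson-Lindenstrauss embeddings into arbitrary normed spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We study how far the dimension of a finite Euclidean dataset can be reduced if the target may be any normed space. We show that $N$ points always embed with distortion $1+\eps$ into a normed space of dimension $O(\eps^{-1}\log N)$, and that this is optimal for $\eps\geq N^{-0.99}$. As Euclidean targets require dimension of order $\eps^{-2}\log N$, this answers a question of Naor. Our norms are built from binarized Johnson-Lindenstrauss embeddings, which compare the entries of a Gaussian projection with uniformly random thresholds. For well-separated subsets of the sphere, a class that is already worst-case for Euclidean targets, we exploit the bias of this binarization to go further. Every such set embeds isometrically in dimension $O(\log N)$, and a single normed space of dimension $O(\eps^{-2}\log N/\log(1/\eps))$ contains all of them with distortion $1+\eps$. Both bounds are shown to be sharp, the second for $\eps\geq N^{-0.49}$.
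\end{abstract}

\section{Introduction}

A basic way to cope with a high-dimensional dataset is to replace its points by short vectors from which the original distances can still be read off. We say that $\D\subset\R^n$ \emph{embeds with distortion $1+\eps$} into a normed space $X$ if some map $F:\D\to X$ satisfies
\begin{equation}\label{eq:distortion}
\eu{x-y}\leq\|F(x)-F(y)\|_X\leq(1+\eps)\eu{x-y}\qquad\text{for all }x,y\in\D.
\end{equation}
The goal is to make the dimension of $X$ as small as possible.

By the Johnson-Lindenstrauss lemma \cite{JL84}, a set of $N$ points embeds with distortion $1+\eps$ into a Euclidean space of dimension $O(\eps^{-2}\log N)$, and a Gaussian random matrix provides the embedding. Among Euclidean targets nothing more can be gained. Larsen and Nelson \cite{LN17} proved that the bound is optimal for $\eps\geq N^{-0.49}$, and the optimal dimension is now known for all $\eps$ by the work of Alon and Klartag \cite{AK17} and Jain \cite{Jain26}.

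These lower bounds rely on the inner product of the target, whereas \eqref{eq:distortion} only asks for a norm. In his survey for the 2018 International Congress, Naor \cite{Naor18} raised the question whether Euclidean data can be compressed further if other norms are allowed. To make this precise, let $k(N,\eps)$ be the least $k$ such that every Euclidean set of at most $N$ points embeds with distortion $1+\eps$ into \emph{some} normed space of dimension at most $k$. In Naor's notation this is $\mathsf{k}_N^{1+\eps}(\ell_2,\ell_\infty)$. To our knowledge, the best available estimates were
\[
\log N\lesssim k(N,\eps)\lesssim\eps^{-2}\log(2+\eps^2N),
\]
from a comparison of volumes and from the Euclidean case, respectively.

One may also require that the norm be chosen before the dataset is seen. For this variant, Chiclana and Iwen \cite{CI25} showed that no norm improves on the Euclidean one by more than a factor of order $\log(1/\eps)$. Their result leaves open whether any improvement is possible.

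\subsection{Main results}

We determine the order of $k(N,\eps)$, and we settle the variant with a fixed norm for well-separated subsets of the sphere. Our tool is the binarized Johnson-Lindenstrauss embedding of Dirksen and Stollenwerk \cite{DS20},
\begin{equation}\label{eq:f}
f:\R^n\to\{-1,1\}^m,\qquad f(x)=\sign(Ax+\tau),
\end{equation}
where $A\in\R^{m\times n}$ is standard Gaussian and $\tau$ is an independent vector, uniformly distributed in $[-\la,\la]^m$. In \cite{DS20} the strings $f(x)$ are the final output, from which distances and inner products are estimated up to an additive error. Here we use them to build norms.

In the first result, the strings are the normals to the facets of the unit ball. We write
\[
\Dnc=\Big\{\frac{x-y}{\eu{x-y}}\ :\ x,y\in\D,\ x\neq y\Big\}
\]
for the set of normalized chords of $\D$.

\begin{thm}\label{thm:general}
Let $\D\subset\R^n$ consist of $N\geq2$ points, let $\eps\in(0,1]$ and $\eta\in(0,\frac12]$, and suppose that
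\[
m\gtrsim\eps^{-1}\log(N/\eta).
\]
Let $f$ be the map \eqref{eq:f} with $\la=1$. Then, with probability at least $1-\eta$,
\begin{equation}\label{eq:norm}
\|z\|_{\D}=\max_{u\in\Dnc}\frac{|\skp{f(u)}{z}|}{\skp{f(u)}{Au}}
\end{equation}
defines a seminorm on $\R^m$ for which
\[
\eu{x-y}\leq\|Ax-Ay\|_{\D}\leq(1+\eps)\eu{x-y}\qquad\text{for all }x,y\in\D.
\]
In particular, $k(N,\eps)\lesssim\eps^{-1}\log N$.
\end{thm}

The embedding is thus the usual data-oblivious Gaussian matrix, with fewer rows, and only the norm depends on $\D$. With $m\simeq\delta^{-2}\log N$ rows, the bit strings determine inner products up to an error $\delta$. The denominator in \eqref{eq:norm} removes the resulting error in the length of $u$. What remains is a tilt of the corresponding facet by about $\delta$, and since the sphere is curved, this costs only $\delta^2$.

Our second result concerns \emph{$\sigma$-separated} sets, by which we mean sets of Euclidean unit vectors with mutual distances at least $\sigma$.

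\begin{thm}\label{thm:separated}
There is an absolute constant $C>0$ such that the following holds for all $N\geq2$ and $\sigma\in(0,1]$.
\begin{enumerate}
\item[(i)] Every $\sigma$-separated set of at most $N$ points embeds isometrically into a normed space of dimension at most $e^{C/\sigma^2}\log N$.
\item[(ii)] For every $\eps\in(0,\frac12]$ there is a normed space $X$, depending only on $N$, $\sigma$ and $\eps$, with
\[
\dim X\leq\frac{C}{\sigma^4}\cdot\frac{\log N}{\eps^2\log(1/\eps)},
\]
into which every $\sigma$-separated set of at most $N$ points embeds with distortion $1+\eps$.
\end{enumerate}
\end{thm}

The proof makes use of the finite range of the thresholds. Because of it, the rescaled Hamming distance between $f(x)$ and $f(y)$ underestimates $\eu{x-y}$. In \cite{DS20} this bias is made negligible by taking $\la$ large. We show that on a separated set the bias is almost the same for all pairs, so that the missing part of the distance is a nearly equilateral metric. Such a metric can be realized exactly by a second norm. For part (ii), this second norm reads the missing part from a finer binary code, of which about $\log(1/\eps)$ bits are stored in each real coordinate.

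\subsection{Optimality of the results}

Theorem~\ref{thm:lowerGeneral} below provides a lower bound that matches Theorem~\ref{thm:general} and applies to all norms and all embeddings, linear or not. Together they give
\[
k(N,\eps)\simeq\eps^{-1}\log N\qquad\text{for }N^{-0.99}\leq\eps\leq1.
\]
Hence, for $\eps\geq N^{-0.49}$, a free choice of norm lowers the Johnson-Lindenstrauss dimension by a factor of order exactly $1/\eps$.

For fixed $\sigma$, part (i) of Theorem~\ref{thm:separated} is optimal by a comparison of volumes. Theorem~\ref{thm:lowerSeparated} shows that part (ii) is optimal for $\eps\geq N^{-0.49}$, and that in this range a Euclidean space needs dimension of order $\eps^{-2}\log N$ already for $1$-separated sets. On this class, then, the optimal dimensions for a Euclidean target, for the best fixed norm, and for a norm adapted to the data are of the orders
\[
\frac{\log N}{\eps^2},\qquad\frac{\log N}{\eps^2\log(1/\eps)},\qquad\log N.
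\]

Two questions are not settled here. We do not determine $k(N,\eps)$ for $\eps$ close to $1/N$, and we do not know whether Theorem~\ref{thm:separated}(ii) extends to arbitrary datasets. Let us also stress that our results concern the dimension only. Evaluating \eqref{eq:norm} takes $O(N^2m)$ operations, and we have no efficient way to evaluate the norm in Theorem~\ref{thm:separated}(ii).

\subsection{Related work}

We group the literature according to the target of the embedding.
\par\vspace{0.1cm}
\textbf{Euclidean targets.} Alon \cite{Alon03} proved that the regular simplex requires dimension $\eps^{-2}\log N/\log(1/\eps)$, up to a constant. Larsen and Nelson \cite{LN17} removed the factor $\log(1/\eps)$ for other sets, by turning an embedding into a short encoding of a family of sparse vectors. Alon and Klartag \cite{AK17} determined how many bits are needed to store all inner products up to an additive error, and \cite[Section~4]{DS20} contains a version of their lower bound for oblivious encodings. Our Lemma~\ref{lem:rank} is the argument of \cite{LN17}, phrased for subspaces of $\ell_\infty^n$. The additional step that makes it applicable to a general norm is Lemma~\ref{lem:linear}, a quantitative version of an idea from Figiel's work on nonlinear isometries \cite{Fig68}.
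\par\vspace{0.1cm}
\textbf{A prescribed norm.} Spaces with large almost Euclidean sections, such as $\ell_1^m$, can take the place of $\ell_2^m$ in the Johnson-Lindenstrauss lemma \cite{FLM77}, and fast embeddings into $\ell_1^m$ and $\ell_p^m$ are given in \cite{DMS22,CI25}. None of these goes below dimension $\eps^{-2}\log N$. The lower bound of \cite{CI25} is of order $\eps^{-2}\log(\eps^2N)/\log(1/\eps)$. Theorem~\ref{thm:general} shows that it fails once the norm may depend on the data, and Theorem~\ref{thm:separated}(ii) shows that it is attained on separated sets.
\par\vspace{0.1cm}
\textbf{A norm adapted to the data.} Johnson, Lindenstrauss and Schechtman \cite{JLS87} and Matou\v{s}ek \cite{Mat96} studied embeddings of general finite metric spaces into normed spaces chosen for the purpose. There the dimension has to be polynomial in $N$ for any fixed distortion. Defining a norm by one functional for each pair of points is a standard device in this area. Lemma~\ref{lem:read} rests on the fact that differences of random points are in convex position, which is akin to the neighborliness of random symmetric polytopes \cite{Don06,LN06}.
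\par\vspace{0.1cm}
\textbf{The Hamming cube.} Signs of Gaussian projections encode angles \cite{GW95,Cha02,PV14}. Uniformly random thresholds were used to encode Euclidean distances in \cite{DM21}, and the near-isometric embedding \eqref{eq:f} is from \cite{DS20}. Lemma~\ref{lem:bias} refines the bias estimate in \cite[Lemmas~2.1 and~2.2]{DS20}. Lemma~\ref{lem:inner} is a version with thresholds of an estimate that is well known in one-bit compressed sensing \cite{PV13}.

\subsection{Organization}

Sections~\ref{sec:general} and~\ref{sec:separated} contain the proofs of Theorems~\ref{thm:general} and~\ref{thm:separated}, respectively. The lower bounds are stated and proved in Section~\ref{sec:lower}.

\subsection{Notation}

We put $[n]=\{1,\ldots,n\}$, write $e_1,\ldots,e_n$ for the standard basis of $\R^n$, and write $1_S\in\R^n$ for the indicator vector of $S\subset[n]$. The Hamming distance is $d_H$. The sign function acts entrywise, with $\sign(0)=1$. The letter $g$ stands for a standard Gaussian variable, and logarithms are natural. For $\la>0$ we let
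\[
T_\la(a)=\max\{-\la,\min\{a,\la\}\},\qquad\phi_\la(a)=|a-T_\la(a)|=\max\{|a|-\la,0\}.
\]
If $t$ is uniformly distributed in $[-\la,\la]$, then for all $a,b\in\R$,
\begin{equation}\label{eq:threshold}
\E\sign(a+t)=\frac{T_\la(a)}{\la},\qquad\bP\big(\sign(a+t)\neq\sign(b+t)\big)=\frac{|T_\la(a)-T_\la(b)|}{2\la}.
\end{equation}
A seminorm on $\R^m$ is identified with the normed space obtained by factoring out its kernel, which has dimension at most $m$. The letters $c,C$ denote positive absolute constants. We write $a\lesssim b$ for $a\leq Cb$, and $a\simeq b$ for $a\lesssim b\lesssim a$. In a hypothesis, $a\gtrsim b$ means that $a\geq Cb$ for a sufficiently large $C$.

\section{Proof of Theorem~\ref{thm:general}}\label{sec:general}

In this section $f$ is the map \eqref{eq:f} with $\la=1$, and $\kappa=\bP(|g|\leq1)$. We need one preparatory estimate. It says that $f(u)$, paired with an unquantized projection $Aw$, recovers $\skp{u}{w}$ with an error proportional to the length of $w$.

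\begin{lemma}\label{lem:inner}
Let $u,w\in\R^n$ with $\eu{u}=1$. For every $\delta>0$,
\[
\bP\Big(\Big|\frac{1}{\kappa m}\skp{f(u)}{Aw}-\skp{u}{w}\Big|>\delta\eu{w}\Big)\leq2\exp(-c\delta^2m).
\]
\end{lemma}

\begin{proof}
Let $a_1,\ldots,a_m$ be the rows of $A$. Then $\skp{f(u)}{Aw}$ is the sum of the independent random variables
\[
Z_i=\sign(\skp{a_i}{u}+\tau_i)\skp{a_i}{w}.
\]
Write $w=\skp{u}{w}u+w'$ with $w'$ orthogonal to $u$. The variable $\skp{a_i}{w'}$ is centered and independent of $(\skp{a_i}{u},\tau_i)$. By \eqref{eq:threshold} and Gaussian integration by parts,
\[
\E Z_i=\skp{u}{w}\,\E[gT_1(g)]=\kappa\skp{u}{w}.
\]
Moreover, $|Z_i|$ is distributed as $\eu{w}|g|$, so $Z_i-\E Z_i$ has subgaussian norm at most $C\eu{w}$. The claim follows from Hoeffding's inequality for subgaussian variables \cite[Section~2.6]{Ver18}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
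Set $\delta=\sqrt{\eps}/2\leq\frac12$. For all $u,v\in\Dnc$ we apply Lemma~\ref{lem:inner} with $w=u$ and with $w=v-u$. These are at most $2N^4$ events, so by the assumption on $m$ and the union bound, all of the estimates hold with probability at least $1-\eta$. We work on this event.

The choice $w=u$ gives
\begin{equation}\label{eq:denominator}
\frac{1}{\kappa m}\skp{f(u)}{Au}\geq1-\delta\geq\frac12,
\end{equation}
so \eqref{eq:norm} defines a seminorm. Since $u$ and $v$ are unit vectors, $\skp{u}{v-u}=-\frac12\eu{v-u}^2$. The choice $w=v-u$ therefore gives
\begin{equation}\label{eq:curvature}
\frac{1}{\kappa m}\skp{f(u)}{A(v-u)}\leq-\frac12\eu{v-u}^2+\delta\eu{v-u}\leq\frac{\delta^2}{2}.
\end{equation}
Combining \eqref{eq:denominator} and \eqref{eq:curvature}, we obtain
\[
\frac{\skp{f(u)}{Av}}{\skp{f(u)}{Au}}=1+\frac{\skp{f(u)}{A(v-u)}}{\skp{f(u)}{Au}}\leq1+\delta^2\qquad\text{for all }u,v\in\Dnc.
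\]
The same bound holds with $-v$ in place of $v$, because $\Dnc$ is symmetric. Hence $\|Av\|_{\D}\leq1+\eps$ for every $v\in\Dnc$. Taking $u=v$ in \eqref{eq:norm} shows that $\|Av\|_{\D}\geq1$, and the result follows by homogeneity.
\end{proof}

The argument also works with $Au$ in place of $f(u)$, if Bernstein's inequality is used in Lemma~\ref{lem:inner}. In this theorem, binarization serves to describe each facet by $m$ bits and one scalar at no cost in dimension. In the next section, the proof depends on the thresholds themselves.

\section{Proof of Theorem~\ref{thm:separated}}\label{sec:separated}

Throughout this section, $f$ is the map \eqref{eq:f} with a parameter $\la\geq5$, and
\begin{equation}\label{eq:parameters}
\rho=\sqrt{2\pi}\,\E\phi_\la(g),\qquad\mu=2\exp(-\la^2\sigma^2/8).
\end{equation}
As in \cite{DS20}, we rescale the Hamming distance on $\{-1,1\}^m$ to
\[
d_\la(p,p')=\frac{\sqrt{2\pi}\la}{m}d_H(p,p')=\frac{\sqrt{2\pi}\la}{2m}\|p-p'\|_1.
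\]
The last expression shows that $d_\la$ comes from a norm on $\R^m$. We first compute the bias of $d_\la(f(x),f(y))$ up to a small relative error.

\begin{lemma}\label{lem:bias}
We have $\rho\geq e^{-\la^2}$. If $x,y$ are unit vectors with $\eu{x-y}\geq\sigma$, then
\[
\Big(1-\frac{\mu}{2}\Big)\rho\leq\eu{x-y}-\E\,d_\la(f(x),f(y))\leq\rho.
\]
\end{lemma}

\begin{proof}
For the first claim, we use $\la\geq5$ to find
\[
\rho\geq\sqrt{2\pi}\,\bP(\la+1\leq|g|\leq\la+2)\geq2e^{-(\la+2)^2/2}\geq e^{-\la^2}.
\]
Let $a$ and $b$ be the first entries of $Ax$ and $Ay$. Then $\eu{x-y}=\sqrt{\pi/2}\,\E|a-b|$, while \eqref{eq:threshold} yields
\[
\E\,d_\la(f(x),f(y))=\sqrt{\pi/2}\,\E|T_\la(a)-T_\la(b)|.
\]
The functions $T_\la$ and $r(t)=t-T_\la(t)$ are both nondecreasing, so that $|a-b|=|T_\la(a)-T_\la(b)|+|r(a)-r(b)|$. Consequently,
\begin{equation}\label{eq:exactBias}
\eu{x-y}-\E\,d_\la(f(x),f(y))=\sqrt{\pi/2}\,\E|r(a)-r(b)|.
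\end{equation}
Next, observe that
\begin{equation}\label{eq:pointwise}
\phi_\la(a)+\phi_\la(b)-2\phi_\la\Big(\frac{a+b}{2}\Big)\leq|r(a)-r(b)|\leq\phi_\la(a)+\phi_\la(b).
\end{equation}
Indeed, the upper bound is the triangle inequality, and it is an equality if $r(a)r(b)\leq0$. Otherwise $a$ and $b$ both exceed $\la$ or are both less than $-\la$, and then the left hand side of \eqref{eq:pointwise} vanishes.

Both $a$ and $b$ are standard Gaussian, and $(a+b)/2$ is distributed as $\beta g$, where
\[
\beta^2=1-\tfrac14\eu{x-y}^2\leq1-\tfrac14\sigma^2,\qquad\beta\geq0.
\]
In view of \eqref{eq:exactBias} and \eqref{eq:pointwise}, it remains to show that $\E\phi_\la(\beta g)\leq\frac{\mu}{2}\E\phi_\la(g)$. We may assume $\beta>0$. The function
\[
t\mapsto e^{t^2/2}\,\bP(|g|>t)=\sqrt{2/\pi}\int_0^\infty e^{-ts-s^2/2}\,ds
\]
is decreasing on $[0,\infty)$, and $\beta^{-2}-1\geq\sigma^2/4$. Hence, for $t\geq\la$,
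\[
\bP(\beta|g|>t)\leq e^{-t^2(\beta^{-2}-1)/2}\,\bP(|g|>t)\leq\frac{\mu}{2}\,\bP(|g|>t).
\]
Integrating over $t\in[\la,\infty)$ completes the proof.
\end{proof}

It follows that the part of the distance which $f$ misses is nearly the same for all pairs in a separated set.

\begin{lemma}\label{lem:coarse}
Let $\D$ be a $\sigma$-separated set of at most $N$ points and let $m=\lceil13e^{3\la^2}\log N\rceil$. With positive probability,
\begin{equation}\label{eq:coarse}
\frac{\eu{x-y}-d_\la(f(x),f(y))}{\rho}\in[1-\mu,1+\mu]\qquad\text{for all distinct }x,y\in\D.
\end{equation}
\end{lemma}

\begin{proof}
Put $t=\mu\rho/2$. By Lemma~\ref{lem:bias} we have $t\geq e^{-9\la^2/8}$, and so $t^2/\la^2\geq e^{-3\la^2}$. For a fixed pair, $d_H(f(x),f(y))$ is a sum of $m$ independent indicators. By Hoeffding's inequality, $d_\la(f(x),f(y))$ deviates from its mean by more than $t$ with probability at most
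\[
2\exp\Big(-\frac{mt^2}{\pi\la^2}\Big)\leq2N^{-4}.
\]
The union bound and Lemma~\ref{lem:bias} now give \eqref{eq:coarse}.
\end{proof}

The second ingredient is a norm that realizes nearly equilateral distances. These distances are prescribed in terms of labels, and the norm has to work for every choice of $N$ labels from a much larger set. Note that the number of bits in a label enters the dimension divided by $\log(1/\mu)$.

\begin{lemma}\label{lem:read}
Let $\cL$ be a finite set, $N\geq2$ and $0<\mu\leq2^{-48}$. Let $D(\ell,\ell')=D(\ell',\ell)\in[1-\mu,1+\mu]$ be given for all distinct $\ell,\ell'\in\cL$. Then there is a normed space $Y$ with
\[
\dim Y\lesssim\frac{\log|\cL|}{\log(1/\mu)}+\frac{\log N}{\mu^2}
\]
and the following property. For every $\mathcal{M}\subset\cL$ with $|\mathcal{M}|\leq N$ there are $y_\ell\in Y$, $\ell\in\mathcal{M}$, such that $\|y_\ell-y_{\ell'}\|_Y=D(\ell,\ell')$ for all distinct $\ell,\ell'\in\mathcal{M}$.
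\end{lemma}

\begin{proof}
Let $k$ be the least integer that exceeds both $32\log|\cL|/\log(1/\mu)$ and $4\mu^{-2}\log N$. We identify $\C^k$ with $\R^{2k}$ and use the real inner product. For each $\ell\in\cL$ we will choose a vector $\xi_\ell\in\C^k$ whose entries have modulus $R=(2k)^{-1/2}$. A \emph{difference of type $\{\ell,\ell'\}$}, where $\ell\neq\ell'$, is a vector
\[
z=\theta\xi_\ell-\theta'\xi_{\ell'},\qquad\theta,\theta'\in\{-1,1\}^k,
\]
with the products taken entrywise. If $z$ is a difference, then $-z$ is a difference of the same type.
\par\vskip0.1cm
\textbf{Choice of the vectors $\xi_\ell$.} We claim that they can be chosen so that
\begin{equation}\label{eq:sep}
\eu{z-z'}\geq4\sqrt{\mu}\qquad\text{for all differences $z,z'$ of distinct types.}
\end{equation}
Draw all entries independently and uniformly from the circle of radius $R$. Fix two distinct types and four sign vectors, and let $z,z'$ be the resulting differences. Some label $\ell$ belongs to the first type but not to the second. We condition on all vectors other than $\xi_\ell$.

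If $\eu{z-z'}<4\sqrt\mu$, then $|z_j-z'_j|\leq8\sqrt{\mu}R$ for at least $k/2$ indices $j$. For $s<1$, a disc of radius $sR$ covers a fraction at most $s/2$ of the circle. The events for the individual indices are thus conditionally independent and have probability at most $4\sqrt\mu$ each. It follows that
\[
\bP\big(\eu{z-z'}<4\sqrt\mu\big)\leq2^k(4\sqrt\mu)^{k/2}=(4\mu^{1/4})^k.
\]
There are at most $|\cL|^416^k$ choices of types and signs. Since $\mu\leq2^{-48}$, the probability that \eqref{eq:sep} fails is at most
\[
|\cL|^4(64\mu^{1/4})^k\leq|\cL|^4\mu^{k/8}<1.
\]
We fix vectors $\xi_\ell$ for which \eqref{eq:sep} holds. In particular, every difference $z$ has a unique type $\{\ell,\ell'\}$, and we write $D_z=D(\ell,\ell')$.
\par\vskip0.1cm
\textbf{Definition of the norm.} Call a difference $z$ \emph{good} if $1-\mu\leq\eu{z}^2\leq1+\mu$, and set
\[
\|w\|_Y=\max_{z\text{ good}}D_z\frac{|\skp{z}{w}|}{\eu{z}^2},\qquad w\in\C^k.
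\]
We show that $\|w\|_Y=D_w$ whenever $w$ is a good difference. The choice $z=w$ gives $\|w\|_Y\geq D_w$. For the converse inequality, let $z$ be any good difference.

If $z$ and $w$ have distinct types, then \eqref{eq:sep}, applied to $w$ and $-w$, yields $|\skp{z}{w}|\leq1+\mu-8\mu$. Hence
\[
D_z\frac{|\skp{z}{w}|}{\eu{z}^2}\leq\frac{(1+\mu)(1-7\mu)}{1-\mu}\leq1-\mu\leq D_w.
\]
If both have type $\{\ell,\ell'\}$, then each of $z_j$ and $w_j$ is one of the numbers $\pm(\xi_{\ell,j}+\xi_{\ell',j})$, $\pm(\xi_{\ell,j}-\xi_{\ell',j})$. The sum and the difference of two complex numbers of equal modulus are orthogonal in $\R^2$. So either $w_j=\pm z_j$ or $w_j$ is orthogonal to $z_j$. Summing over $j$ gives $|\skp{z}{w}|\leq\eu{z}^2$, and the term belonging to $z$ is again at most $D_z=D_w$.
\par\vskip0.1cm
\textbf{Choice of the points.} Given $\mathcal{M}$, let $y_\ell=\theta_\ell\xi_\ell$ with independent, uniformly random $\theta_\ell\in\{-1,1\}^k$. For $\ell\neq\ell'$,
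\[
\eu{y_\ell-y_{\ell'}}^2=1-\sum_{j=1}^k\theta_{\ell,j}\theta_{\ell',j}c_j,\qquad\text{where }c_j=2\operatorname{Re}\big(\xi_{\ell,j}\overline{\xi_{\ell',j}}\big).
\]
As $|c_j|\leq1/k$, Hoeffding's inequality shows that $y_\ell-y_{\ell'}$ fails to be good with probability at most $2e^{-k\mu^2/2}<2N^{-2}$. There are fewer than $N^2/2$ pairs, so for some choice of signs all these differences are good. Then $\|y_\ell-y_{\ell'}\|_Y=D(\ell,\ell')$, as required.
\end{proof}

We can now combine the two ingredients.

\begin{proof}[Proof of Theorem~\ref{thm:separated}]
In both parts, $m$ is as in Lemma~\ref{lem:coarse}, $Y$ comes from Lemma~\ref{lem:read}, and $X=\R^m\times Y$ carries the norm
\begin{equation}\label{eq:X}
\|(p,y)\|_X=\frac{\sqrt{2\pi}\la}{2m}\|p\|_1+\rho\|y\|_Y.
\end{equation}
Note that $\mu\leq2^{-48}$ is equivalent to $\la^2\sigma^2\geq392\log2$, which implies $\la\geq5$.
\par\vskip0.1cm
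\textbf{Proof of (i).} Choose $\la$ so that $\mu=2^{-48}$. Given $\D$, fix a realization of $f$ that satisfies \eqref{eq:coarse}. We apply Lemma~\ref{lem:read} with $\cL=\mathcal{M}=\D$, letting $D(x,x')$ be the quotient in \eqref{eq:coarse} for the pair $x,x'$. The map $F(x)=(f(x),y_x)$ then satisfies
\[
\|F(x)-F(x')\|_X=d_\la(f(x),f(x'))+\rho D(x,x')=\eu{x-x'}
\]
for all distinct $x,x'\in\D$. Since $\la^2\simeq\sigma^{-2}$ and $\dim Y\lesssim\log N$, we have $\dim X\leq e^{C/\sigma^2}\log N$.
\par\vskip0.1cm
\textbf{Proof of (ii).} Set $\la^2=\frac13\log(1/\eps)$, so that $\mu=2\eps^{\sigma^2/24}$. If $\mu>2^{-48}$, then $\sigma^2\log(1/\eps)\lesssim1$ and the Johnson-Lindenstrauss lemma already gives the claim with a Euclidean $X$. We may therefore assume $\mu\leq2^{-48}$. In this case
\begin{equation}\label{eq:sizes}
m\lesssim\eps^{-1}\log N,\qquad\mu^{-2}\leq\eps^{-1},\qquad\log(1/\mu)\gtrsim\sigma^2\log(1/\eps).
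\end{equation}

We first construct $X$, without reference to a dataset. Let $b=\lceil4\pi^2(3/\sigma\eps)^2\log N\rceil$ and, for $q,q'\in\{-1,1\}^b$, put
\[
e(q,q')=2\sin\Big(\frac{\pi}{2b}d_H(q,q')\Big).
\]
The label set is $\cL=\{-1,1\}^m\times\{-1,1\}^b$. We define $D((p,q),(p',q'))$ to be the point of $[1-\mu,1+\mu]$ that is closest to
\[
\frac{e(q,q')-d_\la(p,p')}{\rho}.
\]
Let $Y$ be the space that Lemma~\ref{lem:read} provides for these data. By \eqref{eq:sizes},
\[
\dim X\lesssim m+\frac{m+b}{\sigma^2\log(1/\eps)}+\frac{\log N}{\eps}\lesssim\frac{\log N}{\sigma^4\eps^2\log(1/\eps)}.
\]

Now let $\D\subset\R^n$ be $\sigma$-separated with $|\D|\leq N$, and fix a realization of $f$ that satisfies \eqref{eq:coarse}. Let $h(x)=\sign(Bx)$ with a standard Gaussian $B\in\R^{b\times n}$. If $\alpha$ is the angle between $x,x'\in\D$, then $\eu{x-x'}=2\sin(\alpha/2)$, and the entries of $h(x)$ and $h(x')$ differ independently with probability $\alpha/\pi$. Thus
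\[
\big|e(h(x),h(x'))-\eu{x-x'}\big|\leq\pi\Big|\frac1b\,d_H(h(x),h(x'))-\frac{\alpha}{\pi}\Big|.
\]
By Hoeffding's inequality and the union bound, we can fix $B$ so that
\begin{equation}\label{eq:fine}
\big|e(h(x),h(x'))-\eu{x-x'}\big|\leq\frac{\sigma\eps}{3}\qquad\text{for all }x,x'\in\D.
\end{equation}
In particular, the labels $\ell(x)=(f(x),h(x))$, $x\in\D$, are distinct. Take the points $y_{\ell(x)}$ from Lemma~\ref{lem:read} and set $F(x)=(f(x),y_{\ell(x)})$. For distinct $x,x'\in\D$,
\[
\|F(x)-F(x')\|_X=d_\la(f(x),f(x'))+\rho D(\ell(x),\ell(x')).
\]
The nearest point map onto $[1-\mu,1+\mu]$ is $1$-Lipschitz and fixes the quotient in \eqref{eq:coarse}. Together with \eqref{eq:fine}, this yields
\[
\big|\|F(x)-F(x')\|_X-\eu{x-x'}\big|\leq\frac{\sigma\eps}{3}\leq\frac{\eps}{3}\eu{x-x'}.
\]
Since $(1+\eps/3)/(1-\eps/3)\leq1+\eps$, a multiple of $F$ satisfies \eqref{eq:distortion}.
\end{proof}

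\section{Lower bounds}\label{sec:lower}

In this section we show that the dimensions in our main results cannot be reduced. The first statement allows the norm to depend on the dataset.

\begin{thm}\label{thm:lowerGeneral}
Let $N\geq2$ and $N^{-0.99}\leq\eps\leq1$. There is a Euclidean set of at most $N$ points such that every normed space $X$ into which it embeds with distortion $1+\eps$ satisfies
\[
\dim X\geq c\,\eps^{-1}\log N.
\]
\end{thm}

The second statement checks that the bounds of \cite{CI25} and \cite{LN17} remain valid for separated sets.

\begin{thm}\label{thm:lowerSeparated}
Let $N\geq2$ and $N^{-0.49}\leq\eps\leq\frac12$. Suppose that every $1$-separated set of at most $N$ points embeds with distortion $1+\eps$ into the normed space $X$. Then
\[
\dim X\geq\frac{c\log N}{\eps^2\log(1/\eps)}.
\]
If $X$ is Euclidean, then $\dim X\geq c\,\eps^{-2}\log N$.
\end{thm}

We use the standard volumetric estimate: in a normed space of dimension $k$, a ball of radius $R$ contains at most
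\begin{equation}\label{eq:volume}
(1+2R/\Delta)^k
\end{equation}
points with mutual distances at least $\Delta$, and hence has a $\Delta$-net of at most this size. In particular, if $N$ orthonormal vectors embed into $X$ with distortion $2$, then $N\leq5^{\dim X}$. This proves the optimality of Theorem~\ref{thm:separated}(i). It also proves both theorems above when $\eps$ is larger than an absolute constant.

From now on we may therefore assume that $\eps$ is sufficiently small, and consequently that $N$ is sufficiently large. Set
\[
n=\Big\lfloor\frac{N}{5\log N}\Big\rfloor,\qquad r=\lceil n\log(21n)\rceil,
\]
so that $n\leq r$ and $2r+n+1\leq N$. Let $s$ be an integer with $1\leq s\leq N^{0.99}$, to be chosen later. By \cite[Lemma~10.12]{FR13}, there is a family $\cC$ of at least $(n/4s)^{s/2}$ subsets of $[n]$, each of size $s$, any two of which share fewer than $s/2$ elements. As $N$ is large,
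\begin{equation}\label{eq:code}
\log|\cC|\geq c\,s\log N.
\end{equation}
For $S\in\cC$ we define the unit vector $u_S=1_S/\sqrt{s}$.

The following lemma replaces the inner product that a general target lacks. A functional that norms the image of a segment behaves almost linearly near the midpoint of that segment.

\begin{lemma}\label{lem:linear}
Let $u$ be a unit vector and let $\D\subset\R^n$ contain $0$, $u$ and $-u$. Suppose that $F:\D\to X$ satisfies \eqref{eq:distortion} and $F(0)=0$. Then there is a functional $\varphi\in X^*$ such that
\[
|\varphi(F(z))-\skp{u}{z}|\leq2\eps+\tfrac12\eu{z}^2\qquad\text{for all }z\in\D.
\]
\end{lemma}

\begin{proof}
By the Hahn-Banach theorem, there is a $\varphi\in X^*$ of norm $1/(1+\eps)$ with
\[
\varphi(F(u)-F(-u))=\frac{\|F(u)-F(-u)\|_X}{1+\eps}\geq2-2\eps.
\]
The function $\psi=\varphi\circ F$ is $1$-Lipschitz on $\D$ and vanishes at $0$. Hence $|\psi(\pm u)|\leq1$, and it follows that $\psi(u)\geq1-2\eps$ and $\psi(-u)\leq-1+2\eps$. From $\sqrt{1+a}\leq1+a/2$ we get $\eu{u\pm z}\leq1\pm\skp{u}{z}+\frac12\eu{z}^2$. Therefore
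\begin{align*}
\psi(z)&\leq\psi(-u)+\eu{u+z}\leq\skp{u}{z}+2\eps+\tfrac12\eu{z}^2,\\
\psi(z)&\geq\psi(u)-\eu{u-z}\geq\skp{u}{z}-2\eps-\tfrac12\eu{z}^2.\qedhere
\end{align*}
\end{proof}

Next we show, by the encoding argument of \cite{LN17}, that suitable indicator vectors cannot be approximated from a subspace of low dimension.

\begin{lemma}\label{lem:rank}
There are $S_1,\ldots,S_r\in\cC$, not necessarily distinct, with the following property. If $E\subset\R^n$ is a subspace and each $1_{S_j}$ is within $\ell_\infty$-distance $\frac14$ of $E$, then $\dim E\geq\frac14\log|\cC|$.
\end{lemma}

\begin{proof}
Let $k\in[n]$ be the least number such that every tuple $(S_1,\ldots,S_r)\in\cC^r$ admits such a subspace of dimension $k$. We need to show that $k\geq\frac14\log|\cC|$.

Fix a tuple and a corresponding subspace $E$. By Auerbach's lemma, $E$ has a basis $b_1,\ldots,b_k$ with $\|b_i\|_\infty=1$ such that every $y\in E$ has coefficients of absolute value at most $\|y\|_\infty$. Round the entries of each $b_i$ to the nearest multiple of $1/(10k)$, and let $E'$ be the span of the rounded vectors. Any $y\in E$ with $\|y\|_\infty\leq\frac54$ is within distance $\frac54\cdot k\cdot\frac{1}{20k}=\frac1{16}$ of $E'$. Hence each $1_{S_j}$ is within distance $\frac13$ of $E'$.

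The number of possible subspaces $E'$ is at most $(20k+1)^{kn}\leq(21n)^{kn}\leq e^{kr}$. Given $E'$, choose a nearest point in $E'$ for each indicator vector at distance at most $\frac13$ from it. These points have norm at most $\frac43$ and mutual distances at least $\frac13$, so by \eqref{eq:volume} there are at most $9^k$ of them. Counting all tuples, we find
\[
|\cC|^r\leq e^{kr}9^{kr},
\]
and so $\log|\cC|\leq4k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lowerGeneral}]
Let $s=\lfloor1/(64\eps)\rfloor$ and $t=2\sqrt{\eps}$. With $S_1,\ldots,S_r$ from Lemma~\ref{lem:rank}, consider
\[
\D=\{0\}\cup\{\pm u_{S_j}:j\in[r]\}\cup\{te_i:i\in[n]\}.
\]
This set has at most $N$ points. Let $F:\D\to X$ satisfy \eqref{eq:distortion}. After a translation we may assume $F(0)=0$. The subspace
\[
E=\big\{\big(\varphi(F(te_i))\big)_{i\in[n]}\ :\ \varphi\in X^*\big\}\subset\R^n
\]
has dimension at most $\dim X$. For each $j$, Lemma~\ref{lem:linear} yields a functional $\varphi_j$ such that
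\[
\Big|\frac{\sqrt{s}}{t}\varphi_j(F(te_i))-(1_{S_j})_i\Big|\leq\frac{\sqrt{s}}{t}\Big(2\eps+\frac{t^2}{2}\Big)=2\sqrt{\eps s}\leq\frac14\qquad\text{for all }i\in[n].
\]
Thus each $1_{S_j}$ is within $\ell_\infty$-distance $\frac14$ of $E$. By Lemma~\ref{lem:rank} and \eqref{eq:code},
\[
\dim X\geq\tfrac14\log|\cC|\gtrsim\eps^{-1}\log N.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lowerSeparated}]
Let $k=\dim X$ and $s=\lfloor1/(144\eps^2)\rfloor$, where we may assume $s\geq4$. For any $(S_1,\ldots,S_r)\in\cC^r$, distinct points of
\[
\D=\{e_1,\ldots,e_n\}\cup\{u_{S_1},\ldots,u_{S_r}\}
\]
have inner products in $[0,\frac12]$. So $\D$ is $1$-separated and has diameter at most $\sqrt2$. Let $F:\D\to X$ satisfy \eqref{eq:distortion} and $F(e_1)=0$. Then $F(\D)$ lies in the ball of radius $2$.

Fix once and for all an $\eps$-net of this ball with at most $(5/\eps)^k$ points, and move each point of $F(\D)$ to a nearest point of the net. A pair at Euclidean distance $d$ is then represented by a pair whose distance lies in $[d-2\eps,d+4\eps]$. Now $\eu{u_S-e_i}=\sqrt2$ if $i\notin S$, whereas for $i\in S$,
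\[
\eu{u_S-e_i}=\sqrt{2-2/\sqrt{s}}\leq\sqrt2-\frac{1}{\sqrt{2s}}<\sqrt2-8\eps.
\]
The list of the $n+r$ net points therefore determines the tuple $(S_1,\ldots,S_r)$. It follows that $|\cC|^r\leq(5/\eps)^{2kr}$, and the first claim is a consequence of \eqref{eq:code}.

Finally, suppose that $X$ is Euclidean and take the tuple from Lemma~\ref{lem:rank}. The numbers
\[
M_{ji}=1-\tfrac12\|F(u_{S_j})-F(e_i)\|_X^2
\]
satisfy $|M_{ji}-\skp{u_{S_j}}{e_i}|\leq3\eps$. Expanding the square shows that the rows of $M$ lie in a subspace $E$ of dimension at most $k+2$. Since $3\eps\sqrt{s}\leq\frac14$, each $1_{S_j}$ is within $\ell_\infty$-distance $\frac14$ of $E$. Lemma~\ref{lem:rank} and \eqref{eq:code} give $k+2\gtrsim\eps^{-2}\log N$, which proves the second claim.
\end{proof}

\end{document}
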